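\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\newcommand{\Spin}{\textnormal{\#2\textsc{Spin}}(\beta,\gamma,(0,\lambda])}
\newcommand{\BIS}{\textnormal{\#BIS}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\ld}{\lambda^{\dagger}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\artanh}{artanh}

\title{Susceptibility, Phase Coexistence, and a Dichotomy for Ferromagnetic 2-Spin Systems}
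\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Guo and Lu that every ferromagnetic 2-spin system with fields below their threshold $\lambda_c$ has a fully polynomial-time approximation scheme (FPTAS) on general graphs. The key is a new correlation inequality. We also close the remaining gap between algorithms and hardness for bounded fields: there is a threshold $\ld\ge\lambda_c$, defined by a variance bound, such that the partition function has an FPRAS up to and including $\ld$ and is \#BIS-equivalent beyond it.
\end{abstract}

\maketitle

\section{Introduction}

A $2$-spin system is given by an edge matrix $\A=\mat{\beta}{1}{1}{\gamma}$. An instance consists of a graph $G=(V,E)$, in which parallel edges are allowed, and an external field $\pi:V\to\mathbb{R}^+$. A configuration $\sigma:V\to\{0,1\}$ has weight
\[
 w(\sigma)=\prod_{uv\in E}A_{\sigma(u),\sigma(v)}\prod_{v:\,\sigma(v)=0}\pi(v).
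\]
The sum of all weights is the partition function $Z$, and $w/Z$ is the Gibbs measure. We study the \emph{ferromagnetic} case $\beta\gamma>1$, and assume $\beta\le\gamma$ by symmetry. The computational problem is the following.

\begin{description}
\item[Name] $\Spin$.
\item[Instance] A graph $G=(V,E)$ and a field $\pi:V\to(0,\lambda]$.
\item[Output] The partition function $Z$.
\end{description}

For anti-ferromagnetic systems, tree uniqueness separates the easy cases from the hard ones \cite{Wei06,LLY13,Sly10,SS14}. No such classification has been known for ferromagnets. Jerrum and Sinclair \cite{JS93} gave a fully polynomial-time randomized approximation scheme (FPRAS) for the Ising model $\beta=\gamma$ with $\lambda\le1$. Reductions to it cover $\lambda\le\gamma/\beta$ \cite{GJP03,LLZ14}. On the other side, the problem is never harder to approximate than \BIS, the problem of counting independent sets in bipartite graphs \cite{DGGJ04,GJ07}. Put $\Delta_c=\frac{\sqrt{\beta\gamma}+1}{\sqrt{\beta\gamma}-1}$. For $\beta<\gamma$, Liu, Lu, and Zhang \cite{LLZ14} showed \BIS-hardness if $\lambda>(\gamma/\beta)^{(\lfloor\Delta_c\rfloor+2)/2}$, and also if $\beta>1$ and $\lambda>\frac{\gamma-1}{\beta-1}$. They conjectured that a sharp threshold exists for uniform fields.

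Guo and Lu \cite{GL18} introduced
\[
 \lambda_c:=(\gamma/\beta)^{(\Delta_c+1)/2}
\]
and gave an FPTAS for $\lambda<\lambda_c$, provided that $\beta\le1$. They left two problems open. The first is their conjecture that the condition $\beta\le1$ can be dropped, although strong spatial mixing then fails. The second is to find the exact threshold between $\lambda_c$ and the hardness bound.

For $\beta>1$, later work reached the smaller value $\lambda^\star=(\gamma/\beta)^{\pi/(2\arctan\sqrt{\beta\gamma-1})}$. Below it, Guo, Liu, and Lu \cite{GLL20} gave an FPTAS for bounded degree graphs, and recently Feng, Guo, and Y.~Yang \cite{FGY26b} gave an FPRAS for general graphs. For $\beta\le1$, Feng, Guo, and M.~Yang \cite{FGY26a} obtained faster algorithms below $\lambda_c$.

\subsection{Our Contribution}

We address both problems. Let $X_v$ be the indicator of $\sigma(v)=0$. Our starting point is a bound on the susceptibility that holds in every graph.

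\begin{theorem}\label{thm:susc}
Let $\beta\gamma>1$ and $\beta\le\gamma$. If all fields lie in $(0,\lambda_c]$, then for every vertex $v$,
\[
 \sum_{w\in V}\log\frac{\lambda_c}{\pi(w)}\cdot\Cov(X_v,X_w)\le\max\Big\{1,\frac{\log\lambda_c}{2}\Big\}.
\]
\end{theorem}

For the Ising model this follows from the GHS inequality \cite{GHS70}. In general, the equivalent Ising model has fields of both signs, and GHS does not apply. We use Theorem~\ref{thm:susc} to prove the conjecture of Guo and Lu.

\begin{theorem}\label{thm:fptas}
Let $\beta\gamma>1$, $\beta\le\gamma$, and $\lambda<\lambda_c$. Then $\Spin$ has an FPTAS.
\end{theorem}

To describe the exact threshold, call a vertex \emph{light} if its field is at most $\gamma^{-4}$. Such a vertex has room for a few more edges, because their effect can be offset by raising its field. Let
\[
 K(\lambda):=\sup\Var\Big(\sum_{w\text{ light}}c_wX_w\Big),
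 \qquad \ld:=\sup\{\lambda: K(\lambda)<\infty\},
\]
where the first supremum is over all instances with fields in $(0,\lambda]$ and all real vectors $c$ with $\|c\|_2\le1$.

\begin{theorem}\label{thm:dichotomy}
Let $\beta\gamma>1$ and $\beta<\gamma$. Then $\lambda_c\le\ld<\infty$, and $\ld<\frac{\gamma-1}{\beta-1}$ if $\beta>1$. Moreover:
\begin{enumerate}
\item if $\lambda\le\ld$, then $\Spin$ has an FPRAS;
\item if $\lambda>\ld$, then $\Spin$ is \BIS-equivalent under approximation-preserving reductions.
\end{enumerate}
\end{theorem}

For example, let $\beta=2$ and $\gamma=3$. Earlier algorithms stop at $\lambda^\star\approx1.740$. Here $\lambda_c\approx1.984$, and the threshold $\ld$ lies in $[\lambda_c,2)$.

The proof of Theorem~\ref{thm:susc} avoids the self-avoiding walk tree, whose pinnings are the obstacle when $\beta>1$. We instead split a vertex in two and choose the fields of the two halves so that the inequality survives gluing them back. This is reminiscent of Asano's contraction, which is used in \cite{GLL20}. Our potential function agrees with the one behind \cite{GL18} on part of its range, and we rely on their key inequality. The FPTAS follows the error-halving scheme of Chen, Feng, Guo, Zhang, and Zou \cite{CFG25}. Monotonicity lets us dispense with their linear program and their degree bound.

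The FPRAS is a variant of the Swendsen--Wang chain. We analyse it by revealing edges in a random order, in the spirit of \cite{ALO20,CE22}. As in the work on critical systems \cite{BD24,CCYZ25}, we can afford a polynomial loss in total. The new point is that a revealed edge may create light vertices, so that a bound on light vertices is enough. For hardness, we turn one finite instance with large variance into a family with two coexisting phases, using Ruozzi's theorem \cite{Ruo12}. Phase gadgets in reductions go back to \cite{Sly10,CGG16}, and the tuning of a first-order transition to \cite{GJ12}.

Some questions remain. We have no closed form for $\ld$, and our algorithm for $\lambda_c\le\lambda\le\ld$ is randomized. The algorithms cover simple graphs and uniform fields. The hardness proof uses non-uniform fields and possibly parallel edges, so it does not settle the uniform-field conjecture of \cite{LLZ14}.

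\section{Preliminaries}

Throughout, $\beta\gamma>1$ and $\beta\le\gamma$, so $\gamma>1$. In computational statements $\beta$ and $\gamma$ are fixed rationals and the input fields are rational. Write $\lambda_v=\pi(v)$, $p_v=\E X_v$, and $R_v=p_v/(1-p_v)$. For two given vertices, $P_{00}$ and $P_{11}$ are the probabilities that both have spin $0$, or both have spin $1$.

A \emph{$\lambda$-instance} has all fields in $[0,\lambda]$. Field $0$ pins a vertex to spin $1$, and bounds proved for positive fields extend to this case by continuity. Whenever a loop arises, we remove it and multiply the field of its vertex by $\beta/\gamma\le1$.

\subsection{Correlation Inequalities}

The Gibbs measure and its marginals are log-supermodular, so increasing functions are positively correlated \cite{FKG71}. We use a standard consequence \cite{New80}. If flipping $X_u$ changes $f$ by at most $a_u$ and $g$ by at most $b_u$, for each $u$, then
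\begin{equation}\label{eqn:newman}
 |\Cov(f,g)|\le\sum_{u,w}a_ub_w\Cov(X_u,X_w).
\end{equation}
Indeed, the functions $\sum_u a_uX_u\pm f$ and $\sum_u b_uX_u\pm g$ are increasing.

The following facts about $\lambda_c$ are due to Guo and Lu.

\begin{lemma}[{\cite[Section 3.2]{GL18}}]\label{lem:GL}
We have $\lambda_c(\beta-1)\le\gamma-1$. For $0<x\le\lambda_c$,
\[
 \frac{(\beta\gamma-1)x}{(\beta x+1)(x+\gamma)}\log\frac{\lambda_c}{x}\le\log\frac{x+\gamma}{\beta x+1}.
\]
\end{lemma}

\subsection{The Random Cluster Formulation}

Suppose $\beta\ge1$, and put $\theta=\frac{\beta-1}{\gamma-1}\in[0,1]$. Then
\[
 \A=\mat{1}{1}{1}{1}+(\gamma-1)\diag(\theta,1).
\]
Expanding this sum at every edge gives a joint law of $\sigma$ and $\omega\in\{0,1\}^E$. The edge $e$ is \emph{open} ($\omega_e=1$) if the second term is chosen, and \emph{closed} otherwise. Conditioning $uv$ to be closed deletes it. Conditioning it to be open contracts it to a vertex of field $\theta\lambda_u\lambda_v$. If $\lambda\theta\le1$, both operations preserve $\lambda$-instances. This formulation, and item (1) below, appear in \cite{GL18}.

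\begin{lemma}\label{lem:RC}
Let $\Lambda\ge1$ satisfy $\Lambda(\beta-1)\le\gamma-1$. In every $\Lambda$-instance:
\begin{enumerate}
\item $R_v\le\lambda_v$ for all $v$;
\item if $\beta\ge1$, then the law of $\omega$ is log-supermodular and $\E[X_v\mid\omega]$ is decreasing in $\omega$;
\item $\Cov\big(X_w,\ (1-X_u)(1-X_v)+X_uX_v/\Lambda\big)\le0$ for all $u,v,w$.
\end{enumerate}
\end{lemma}

The proof is in Section~\ref{sec:missing}.

\subsection{Light Leaves}

Attach a new leaf of field $s=\gamma^{-4}$ to a vertex $u$. Summing over the spin of the leaf multiplies $\lambda_u$ by
\[
 r:=\frac{\beta s+1}{s+\gamma}\in[1/\gamma,1].
\]
Given the other spins, the expected indicator of the leaf is an affine function of $X_u$ with slope $\rho:=\frac{\beta s}{\beta s+1}-\frac{s}{s+\gamma}>0$. Hence, if distinct leaves $z_i$ are attached to vertices $u_i$ (possibly repeated), then
\begin{equation}\label{eqn:leaves}
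 \Var\Big(\sum_ic_iX_{z_i}\Big)\ge\rho^2\Var\Big(\sum_ic_iX_{u_i}\Big).
\end{equation}

\section{Approximation below $\lambda_c$}

\subsection{The Susceptibility Bound}

Let $\Lambda=\lambda_c$, $L=\log\Lambda$, and $\kappa=L/\sinh L$. If $L=0$, we read $\kappa$ and $L\coth L$ as $1$. Define
\[
 \psi_1(x)=\log\frac{\Lambda}{x},\qquad
 \psi_2(x)=\kappa\,\frac{(\Lambda-x)(1+x)}{(1+\Lambda)x}.
\]
Both equal $2L$ at $x=1/\Lambda$. Our potential is $\psi=\psi_2$ on $(0,1/\Lambda]$ and $\psi=\psi_1$ on $[1/\Lambda,\Lambda]$. Put $\varphi(p)=p(1-p)\psi(\frac{p}{1-p})$, so that
\begin{equation}\label{eqn:affine}
 \varphi(p)=\kappa\Big(\frac{\Lambda}{1+\Lambda}-p\Big)\qquad\text{for }p\le\frac1{1+\Lambda}.
\end{equation}
The properties we need are collected in the next lemma, which is proved in Section~\ref{sec:missing}.

\begin{lemma}\label{lem:psi}
\begin{enumerate}
\item The function $\psi(x)+\log x$ is non-increasing on $(0,\Lambda]$.
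\item For $0<x\le\Lambda$, we have $\frac{(\beta\gamma-1)x}{(\beta x+1)(x+\gamma)}\,\psi(x)\le\psi\big(\Lambda\frac{\beta x+1}{x+\gamma}\big)$.
\item If $0<p_1,p_2\le\frac{\Lambda}{1+\Lambda}$ and $p_1+p_2\le1$, then
\[
 \varphi(p_1)+\varphi(p_2)\le\kappa\big(\Lambda(1-p_1)(1-p_2)-p_1p_2/\Lambda\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:susc}]
In any instance with fields in $(0,\Lambda]$, let $\partial$ denote the derivative at $t=0$ when each $\lambda_w$ is multiplied by $(\Lambda/\lambda_w)^t$. Thus
\[
 \partial\,\E f=\sum_w\log(\Lambda/\lambda_w)\Cov(f,X_w).
\]
We show that
\begin{equation}\label{eqn:main}
 \partial\log R_v\le\psi(R_v),\qquad\text{or equivalently}\qquad\partial p_v\le\varphi(p_v).
\end{equation}
This suffices, since $\varphi\le\max\{1,L/2\}$. We induct on the number of edges, and then on the degree of $v$. The quantity $\partial\log R_v+\log R_v$ does not depend on $\lambda_v$. By Lemma~\ref{lem:psi}(1), we may therefore assume $\lambda_v=\Lambda$.

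If $v$ is isolated, both sides of \eqref{eqn:main} vanish. If $v$ has degree one, let $x$ be the ratio of its neighbour in $G-v$. Then $R_v=\Lambda\frac{\beta x+1}{x+\gamma}$, and \eqref{eqn:main} follows from the chain rule, induction, and Lemma~\ref{lem:psi}(2).

Otherwise, split $v$ into vertices $v_1,v_2$ of smaller degree, and give each a field $y\le\Lambda$ to be chosen. Let $p_1,p_2,P_{00},P_{11}$ refer to $v_1,v_2$ in the new instance. Then
\begin{equation}\label{eqn:split}
 \frac{P_{00}}{P_{11}}=\frac{y^2R_v}{\Lambda},\qquad
 \partial\log\frac{P_{00}}{P_{11}}=\partial\log R_v+2\log\frac{\Lambda}{y},\qquad
 p_1+p_2=1+P_{00}-P_{11}.
\end{equation}
Induction gives $\partial p_i\le\varphi(p_i)$.

\emph{Case 1: $R_v\ge1/\Lambda$.} Take $y=\sqrt{\Lambda/R_v}$. Then $P_{00}=P_{11}$ and $p_1+p_2=1$. The ratios $R_1,R_2$ of $v_1,v_2$ have product $1$ and are at most $\Lambda$, so both lie in $[1/\Lambda,\Lambda]$. Hence
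\[
 P_{00}\,\partial\log\frac{P_{00}}{P_{11}}=\partial p_1+\partial p_2
 \le p_1p_2\Big(\log\frac{\Lambda}{R_1}+\log\frac{\Lambda}{R_2}\Big)=2Lp_1p_2\le2LP_{00},
\]
where the last step is FKG. By \eqref{eqn:split}, $\partial\log R_v\le2L-\log(\Lambda R_v)=\psi(R_v)$.

\emph{Case 2: $R_v<1/\Lambda$.} Take $y=\Lambda$, and put
\[
 D=P_{11}+P_{00}/\Lambda,\qquad S=P_{11}-P_{00}=1-p_1-p_2.
\]
Then $S>0$, $p_v=P_{00}/(\Lambda D)$, and $(1+\Lambda)p_v=1-S/D$. Lemma~\ref{lem:RC}(3) gives $\partial D\le0$. Therefore
\begin{align*}
 (1+\Lambda)D\,\partial p_v&=-\partial S+\frac SD\,\partial D\le\varphi(p_1)+\varphi(p_2)\\
 &\le\kappa\big(\Lambda(1-p_1)(1-p_2)-p_1p_2/\Lambda\big)\\
 &\le\kappa(\Lambda P_{11}-P_{00}/\Lambda)=(1+\Lambda)D\,\varphi(p_v).
\end{align*}
The second line is Lemma~\ref{lem:psi}(3). The third holds because $P_{11}$ and $P_{00}$ exceed $(1-p_1)(1-p_2)$ and $p_1p_2$ by the same amount $\Cov(X_{v_1},X_{v_2})\ge0$. The final equality is \eqref{eqn:affine}.
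\end{proof}

\subsection{The Deterministic Algorithm}

The case $\beta\le1$ of Theorem~\ref{thm:fptas} is the main theorem of \cite{GL18}. For the rest of this section, fix $1<\beta\le\gamma$ and a rational $\lambda<\lambda_c$. Note that $\lambda\theta<1$.

\begin{lemma}\label{lem:edges}
There is a constant $C$ such that in every $\lambda$-instance, for every $v$,
\[
 \sum_w\Cov(X_v,X_w)\le C\qquad\text{and}\qquad\sum_e|\Cov(X_v,\omega_e)|\le C.
\]
\end{lemma}

\begin{proof}
The first bound is immediate from Theorem~\ref{thm:susc}. For the second, suppose $\beta<\gamma$; the Ising case is in Section~\ref{sec:missing}. Choose $c>0$ so small that $(\beta',\gamma')=(\beta e^c,\gamma e^{-c})$ satisfies $\beta'<\gamma'$ and $\lambda\le\lambda_c(\beta',\gamma')$. Our Gibbs measure is that of the system $(\beta',\gamma')$ with fields $\lambda_we^{-c\deg(w)}$. So Theorem~\ref{thm:susc} bounds $\sum_w\deg(w)\Cov(X_v,X_w)$.

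For $e=ab$, the function $\E[\omega_e\mid\sigma]$ takes values in $[0,1]$ and depends only on $X_a,X_b$. By \eqref{eqn:newman}, $|\Cov(X_v,\omega_e)|\le\Cov(X_v,X_a+X_b)$. Now sum over $e$.
\end{proof}

\begin{lemma}\label{lem:halving}
There are constants $B,\eta_0>0$ such that the following holds for all rational $\lambda'\in(0,\lambda]$ and all $\eta\le\eta_0$. Given a procedure that estimates marginals in $\lambda'$-instances within additive error $\eta$, we can estimate them within $\eta/2$. This takes polynomial time and at most $B$ calls to the procedure, on graphs no larger than the input.
\end{lemma}

\begin{proof}
We clip all answers of the procedure to $[0,\frac{\lambda'}{1+\lambda'}]$. Let $p_v$ be the marginal we want.

\emph{Edges.} A non-loop edge $ab$ is open with probability $q=\frac{\gamma-1}{\gamma}P_{11}+\frac{\beta-1}{\beta}P_{00}$. By FKG and Lemma~\ref{lem:RC}(1),
\[
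 q_0:=\frac{1-1/\gamma}{(1+\lambda)^2}\le q\le1-\frac1\gamma .
\]
We have $P_{11}=(1-p_a)(1-p_b')$, where $p'_b$ is the marginal of $b$ after setting $\lambda_a=0$. Also $P_{00}=p_a+p_b-1+P_{11}$. So three calls give an estimate $\hat q\in[0,1]$ with $|\hat q-q|\le6\eta$.

\emph{Small fields.} Suppose $w$ has field $y\lambda'$. Let $G^0$ and $G^1$ be the instances in which this field is replaced by $0$ and by $\lambda'$. Since the weights are affine in the field,
\[
 p_v(G)=(1-\xi)\,p_v(G^0)+\xi\,p_v(G^1),\qquad\xi=\frac{y}{1-(1-y)p_w(G^1)}.
\]
On the clipped range of $p_w(G^1)$, we have $0\le\xi\le1$, and both $\xi$ and its derivative are at most $(1+\lambda)^2y$. So two calls on $G^1$ turn an estimate of $p_v(G^0)$ into one of $p_v(G)$, with extra error at most $2(1+\lambda)^2y\eta$. By iteration, if $p_v$ is known exactly after the fields $y_1\lambda',\dots,y_j\lambda'$ are set to $0$, then $2j$ calls estimate $p_v(G)$ within
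\begin{equation}\label{eqn:small}
 2(1+\lambda)^2\eta\sum_iy_i.
\end{equation}

\emph{Exploration.} Let $I$ be a set of edges, and let $U$ consist of $v$ and the endpoints of $I$. We reveal edges one at a time, deleting the closed ones and contracting the open ones. An edge is \emph{available} if it is outside $I$, is unrevealed, and has not become a loop. For each $u\in U$ in turn, repeat the following $t$ times: if the current vertex containing $u$ has an available edge, reveal the first one. This defines a binary decision tree of depth at most $t|U|$.

At a leaf of the tree, call a current vertex \emph{unfinished} if it contains an element of $U$ and has an available edge. After the unfinished vertices are pinned to $1$, the marginal of $v$ depends only on the at most $|U|$ current vertices meeting $U$. It can then be computed exactly, so \eqref{eqn:small} applies to the unfinished vertices.

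If $u\in U$ ends in an unfinished vertex, then all $t$ of its steps were used. Each step multiplies the field of its vertex by at most $\lambda\theta$ with conditional probability at least $q_0$, and fields never increase. Hence
\[
 \E\sum_iy_i\le|U|\big(1-q_0(1-\lambda\theta)\big)^t.
\]
Choose $t$, depending only on $|I|$, so that the expected error at the leaves is at most $\eta/8$.

\emph{Propagation.} For a node $\tau$, let $p_\tau$ be the conditional marginal of $v$. If $\tau$ is internal, let $q_\tau$ be the conditional probability that its edge is open. Then $p_\tau=q_\tau p_{\tau1}+(1-q_\tau)p_{\tau0}$, where $\tau1$ and $\tau0$ are the children. Evaluate this recursion with the estimates $\hat q_\tau$ and the leaf estimates. The errors $\delta_\tau$ satisfy
\[
 \delta_\tau=q_\tau\delta_{\tau1}+(1-q_\tau)\delta_{\tau0}
 +(\hat q_\tau-q_\tau)(p_{\tau1}-p_{\tau0})+(\hat q_\tau-q_\tau)(\delta_{\tau1}-\delta_{\tau0}).
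\]
Every $\delta_\tau$ is $O_{|I|}(\eta)$, so the error at the root is at most
\begin{equation}\label{eqn:root}
 \frac\eta8+6\eta\sum_{\tau\text{ internal}}\Pr(\tau)\,|p_{\tau1}-p_{\tau0}|+O_{|I|}(\eta^2).
\end{equation}
For each edge $e$, the law of total covariance gives
\begin{align*}
 \Cov(X_v,\omega_e)={}&\sum_{\tau\text{ internal}}\Pr(\tau)\,q_\tau(1-q_\tau)(p_{\tau1}-p_{\tau0})\big(\E[\omega_e\mid\tau1]-\E[\omega_e\mid\tau0]\big)\\
 &+\sum_{\tau\text{ leaf}}\Pr(\tau)\Cov(X_v,\omega_e\mid\tau).
\end{align*}
All terms are non-positive, by Lemma~\ref{lem:RC}(2) and FKG. Keep only the nodes that reveal $e$. It follows that the sum in \eqref{eqn:root} is at most
\[
 \frac{\gamma}{q_0}\sum_{e\in Q(I)}|\Cov(X_v,\omega_e)|,
\]
where $Q(I)$ is the set of edges revealed anywhere in the tree.

\emph{Averaging.} Let $I_0=\emptyset$ and $I_{j+1}=I_j\cup Q(I_j)$. The sets $Q(I_j)$ are disjoint, and their sizes are bounded in terms of $j$. Average the estimates obtained from $I_0,\dots,I_{k-1}$. By Lemma~\ref{lem:edges}, the error is at most
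\[
 \frac\eta8+\frac{6\gamma C}{q_0k}\,\eta+O_k(\eta^2).
\]
Choose $k$ and then $\eta_0$ so that this is at most $3\eta/8$. Finally, round the answer to $O(\log(1/\eta))$ bits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fptas}]
We first reach constant accuracy. By Lemma~\ref{lem:edges}, there is a rational $c<1$ such that multiplying all fields of a $\lambda$-instance by $c$ changes each marginal by at most $\eta_0/2$. Thus accuracy $\eta_0/2$ on $c\lambda'$-instances gives accuracy $\eta_0$ on $\lambda'$-instances, and Lemma~\ref{lem:halving} improves this to $\eta_0/2$. When $\lambda'\le\eta_0/2$, the answer $0$ already has this accuracy. A constant number of such steps takes us to $\lambda'=\lambda$.

Applying Lemma~\ref{lem:halving} another $O(\log(1/\eta))$ times gives accuracy $\eta$, in time polynomial in the input size and $1/\eta$. Finally, order the vertices $v_1,\dots,v_n$. Then
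\begin{equation}\label{eqn:telescope}
 Z=\gamma^{|E|}\Big/\prod_{i=1}^n\Pr\big(\sigma(v_i)=1\mid\sigma(v_1)=\dots=\sigma(v_{i-1})=1\big).
\end{equation}
Each factor is a marginal probability in a $\lambda$-instance and is at least $1/(1+\lambda)$. Taking $\eta$ to be a small multiple of $\eps/n$ gives relative error $\eps$.
\end{proof}

\section{Approximation beyond $\lambda_c$}

\begin{proposition}\label{prop:fpras}
Suppose $\lambda\ge1$, $\lambda(\beta-1)<\gamma-1$, and $K(\lambda)<\infty$. Then $\Spin$ has an FPRAS.
\end{proposition}

\begin{proof}
We split $\A$ into three matrices. For a small rational $\eta>0$, put
\[
 \A_*=\eta\mat{r^2}{r}{r}{1},\qquad\A'=\A-\A_*,\qquad
 q=\min\{1,A'_{00}/A'_{01}\},\qquad\A_{\mathrm c}=\frac{A'_{01}}{q}\mat{q^2}{q}{q}{1}.
\]
The remainder $\A_{\mathrm o}=\A'-\A_{\mathrm c}$ equals $\diag(d_0,d_1)$ with $d_0\ge0$. As $\eta\to0$, the pair $(d_0,d_1)$ tends to $(\beta-1,\gamma-1)$ if $\beta\ge1$, and to $(0,\gamma-1/\beta)$ otherwise. Fix $\eta$ so that $\lambda d_0<d_1$.

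Expanding $\A=\A_*+\A_{\mathrm c}+\A_{\mathrm o}$ gives every edge a random label $\ell_e\in\{*,\mathrm c,\mathrm o\}$. Conditioning on $*$ or $\mathrm c$ deletes the edge and multiplies the fields at both ends by $r$ or by $q$. Conditioning on $\mathrm o$ identifies the ends and contributes a factor $d_0/d_1\le1/\lambda$ to the field. So conditioning on any set of labels leaves a $\lambda$-instance.

Our Markov chain samples all labels given $\sigma$, and then a new $\sigma$ given all labels. The first step is independent over edges, and the second over the components of the $\mathrm o$-edges. The chain is reversible and positive semidefinite. Its Dirichlet form at $f$ is $V_E$, where for $S\subseteq E$ we write
\[
 V_S:=\E\Var(f(\sigma)\mid\ell_S).
\]
We compare $V_E$ with $V_\emptyset=\Var f$. Below, $C_1,C_2,C_3$ depend only on $\beta,\gamma,\lambda$. For $j\in\{\mathrm c,\mathrm o\}$, let $g_{j,e}$ be the entrywise ratio $\A_j/\A_*$, evaluated at the spins of the ends of $e$.

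First fix $e\in S$ and condition on $\ell_{S\setminus e}$. Let $\E^*$ and $\Cov^*$ denote further conditioning on $\ell_e=*$. Then
\[
 \Pr(\ell_e=j)=\Pr(\ell_e=*)\,\E^*g_{j,e},\qquad
 \E[f\mid\ell_e=j]-\E^*f=\frac{\Cov^*(f,g_{j,e})}{\E^*g_{j,e}}.
\]
Both ends of $e$ have spin $1$ with probability at least $(1+\lambda)^{-2}$, so $\E^*g_{j,e}$ is bounded below by a positive constant. The variance of $\E[f\mid\ell_e]$ is at most its mean square distance from $\E^*f$. Averaging over $\ell_{S\setminus e}$ therefore gives
\begin{equation}\label{eqn:oneout}
 V_{S\setminus e}-V_S\le C_1\,\E\Big[\mathbf 1_{\ell_e=*}\sum_{j}\Cov(f,g_{j,e}\mid\ell_S)^2\Big].
\end{equation}

Next condition on $\ell_S$, and let $T\subseteq S$ be the set of edges labelled $*$. Replace each factor $r$ at an end of an edge of $T$ by a light leaf. The result is a $\lambda$-instance with the same law on the old vertices. By \eqref{eqn:newman} and \eqref{eqn:leaves}, for every real vector $c$,
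\[
 \Var\Big(\sum_{e\in T}c_eg_{j,e}\Big)
 \le\|g_j\|_\infty^2\Var\Big(\sum_{e=ab\in T}|c_e|(X_a+X_b)\Big)
 \le\frac{2\|g_j\|_\infty^2K(\lambda)}{\rho^2}\|c\|_2^2 .
\]
Taking $c_e=\Cov(f,g_{j,e}\mid\ell_S)$ and using Cauchy--Schwarz, we get
\[
 \sum_{e\in T}\Cov(f,g_{j,e}\mid\ell_S)^2\le C_2\Var(f\mid\ell_S).
\]
Summing \eqref{eqn:oneout} over $e\in S$ now gives $\sum_{e\in S}(V_{S\setminus e}-V_S)\le C_3V_S$.

Let $\bar V_t$ be the average of $V_S$ over sets of size $t$. We have shown that $\bar V_{t-1}\le(1+C_3/t)\bar V_t$. Hence $\Var f\le(3|E|)^{C_3}V_E$, so the spectral gap is inverse polynomial. The all-$1$ configuration has probability at least $(1+\lambda)^{-n}$, and the chain started there mixes in polynomial time. Sampling estimates the factors in \eqref{eqn:telescope}, which gives an FPRAS.
\end{proof}

\section{Phase Coexistence and Hardness}

In this section $\lambda\ge1$. Join two vertices $u,v$ to a new vertex of field $y\le1$. Summing out its spin gives an interaction proportional to $e^{JX_uX_v}\,t^{X_u+X_v}$, where
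\[
 e^J=1+\frac{y(\beta\gamma-1)^2}{(\beta y+\gamma)^2},\qquad t=\frac{\beta y+\gamma}{y+\gamma^2}\ge\frac1\gamma.
\]
Dividing $\lambda_u$ and $\lambda_v$ by $t$ leaves the factor $e^{JX_uX_v}$. We call this a \emph{link of strength $J$}. It raises each of the two fields by a factor of at most $\gamma$. Fix $J_*\in(0,1/2]$, depending only on $\beta$ and $\gamma$, such that all strengths in $(0,2J_*]$ are available.

\begin{proposition}\label{prop:gadget}
Suppose $K(\lambda)>1/J_*$. There is $c_0>0$ such that, for every fixed $k$ and every $\eps\in(0,1)$, there is an instance $\Gamma$ of size $\mathrm{poly}(1/\eps)$ with the following properties.
\begin{enumerate}
\item All fields lie in $(0,\lambda]$, and $k$ designated vertices, the \emph{terminals}, have fields at most $1/\gamma$.
\item The law of the indicators of the terminals is pointwise within a factor $1\pm\eps$ of
\[
 \tfrac12\Ber(q^-)^{\otimes k}+\tfrac12\Ber(q^+)^{\otimes k},
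\]
for some $q^-,q^+\in[c_0,1-c_0]$ with $q^+-q^-\ge c_0$.
\end{enumerate}
With an approximation oracle for $\Spin$, we can find $\Gamma$ and $q^\pm$ with high probability in time $\mathrm{poly}(1/\eps)$.
\end{proposition}

\subsection{Random Lifts}

Fix an instance $G$ with positive rational fields at most $\lambda$, whose set $P$ of light vertices has a covariance matrix $\Sigma$ with an eigenvalue above $1/J_*$. Let $f$ be the law of $(X_w)_{w\in P}$.

Take $N$ copies of $G$. For each $w\in P$, multiply the fields of all copies of $w$ by $e^{h_w}$. Choose a uniformly random permutation $\tau_w$ of $[N]$ without fixed points, and join copies $i$ and $\tau_w(i)$ of $w$ by a link of strength $J_w$, for every $i$. Up to a constant factor, an assignment $x=(x_{i,w})$ to the indicators of these vertices has weight
\begin{equation}\label{eqn:lift}
 \prod_{i=1}^N f(x_i)\prod_{w\in P}\exp\big(h_wx_{i,w}+J_wx_{i,w}x_{\tau_w(i),w}\big).
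\end{equation}
Let $H$ denote entropy, with $H(z)$ the entropy of $\Ber(z)$. For $m\in[0,1]^P$ and $z\in[0,1]$, define
\begin{align*}
 S(m)&=\max\{\E_\nu\log f+H(\nu):\nu\text{ is a law on }\{0,1\}^P\text{ with mean }m\},\\
 I(z,J)&=\max_u\{Ju+H(u,\,z-u,\,z-u,\,1-2z+u)\}-2H(z),\\
 F(m)&=S(m)+\sum_{w\in P}\big(h_wm_w+I(m_w,J_w)\big).
\end{align*}

\begin{lemma}\label{lem:bethe}
The sum of the weights \eqref{eqn:lift} is always at least $e^{N\max F}$. The expected total weight of the assignments with empirical mean $m$ is at most $N^{O(1)}e^{NF(m)}$.
\end{lemma}

\begin{proof}
Ruozzi \cite{Ruo12} proved the following. Consider Boolean variables and log-supermodular factors $f_\alpha$, where variable $i$ occurs in $d_i$ factors. Let $\nu_\alpha$ be laws on the variables of the factors that give each variable $i$ a common mean $m_i$. Then
\[
 \log\sum_x\prod_\alpha f_\alpha(x_\alpha)\ge\sum_\alpha\big(\E_{\nu_\alpha}\log f_\alpha+H(\nu_\alpha)\big)-\sum_i(d_i-1)H(m_i).
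\]
In \eqref{eqn:lift}, each variable occurs in one copy of $f$, which absorbs the fields, and in two links. Using the same laws in all copies gives the first claim.

For the second, at most $e^{NH(\nu)}$ assignments have a given empirical law $\nu$. Fix one, and suppose $zN$ copies of $w$ have value $1$. Under a uniform permutation, exactly $uN$ links join two of them with probability
\[
 \binom{zN}{uN}\binom{N-zN}{zN-uN}\Big/\binom{N}{zN}\le(N+1)\,e^{N(H(u,z-u,z-u,1-2z+u)-2H(z))}.
\]
Excluding fixed points costs a factor of at most $3$ for each $w$. There are only polynomially many choices of $\nu$ and $u$.
\end{proof}

We need the shape of $I$. The optimal $u$ is $u(z,J)=z-d$, where $d\ge0$ solves
\[
 d+(e^J-1)d^2=z(1-z).
\]
As a function of $z(1-z)$, the quantity $d$ is concave, with derivative in $[e^{-J/2},1]$. So for $0\le J\le1$,
\begin{equation}\label{eqn:I}
 I(z,J)=\int_0^Ju(z,t)\,dt,\qquad 0\le\partial_zu\le2,\qquad\partial_z^2u\ge2e^{-1/2}>1.
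\end{equation}

The next lemma, proved in Section~\ref{sec:missing}, reduces several maximizers to exactly two.

\begin{lemma}\label{lem:two}
Let $F_t$, for $0\le t\le t_0$, be continuous functions on $[0,1]$ with $F_t\to F_0$ uniformly as $t\to0$. Suppose that $F_{t'}(x)-F_t(x)-(t'-t)x^2/2$ is convex whenever $t<t'$, and that $F_0$ has at least two maximizers. Then there are arbitrarily small $t>0$ and $|h|$ with the following property. The function $F_t(x)+hx$ attains its maximum at two points $a<b$, and for some $c>0$ it lies below its maximum by at least $c\dist(x,\{a,b\})^2$ for all $x$.
\end{lemma}

\begin{lemma}\label{lem:coexist}
There are $w_0\in P$ and parameters $h_w\le\frac12\log\gamma$ and $J_w\in[J_*,2J_*]$ with the following property. For some $a<b$ and $c>0$, the maximum of $F$ is attained both with $m_{w_0}=a$ and with $m_{w_0}=b$, and
\[
 F(m)\le\max F-c\dist(m_{w_0},\{a,b\})^2\qquad\text{for all }m.
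\]
\end{lemma}

\begin{proof}
Set all $J_w=J_*$. Suppose that $F$ has a unique maximizer $m(h)$ for every $h\in[-2J_*,0]^P$. Then $m(h)$ is continuous. By \eqref{eqn:I} and Brouwer's theorem, some $h$ in this box satisfies
\[
 h_w=-\partial_zI(m_w(h),J_*)\qquad\text{for all }w.
\]
At $m(h)$, the gradient of $F-S$ thus vanishes. Since $S$ is concave, $m(h)$ maximizes $S$, so it is the mean of $f$. The Hessian of $S$ at that point is $-\Sigma^{-1}$. By \eqref{eqn:I}, the Hessian of $F$ there is at least $-\Sigma^{-1}+J_*\mathrm{Id}$. This matrix has a positive eigenvalue, which is a contradiction.

So for some $h$ in the box, $F$ has two maximizers. They differ in some coordinate $w_0$. Let $F_t(x)$ be the maximum of $F$ subject to $m_{w_0}=x$, after $J_{w_0}$ is raised to $J_*+t$. By \eqref{eqn:I}, Lemma~\ref{lem:two} applies and gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gadget}]
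Use the parameters of Lemma~\ref{lem:coexist}. Let $M$ be the average of the indicators of the $N$ copies of $w_0$. Let $\mathcal Z(x)$ be the total weight of the assignments with $M=x$. By Lemma~\ref{lem:bethe} and Markov's inequality, there is a constant $C$ such that, with probability at least $1/2$,
\begin{equation}\label{eqn:markov}
 \sum_x\mathcal Z(x)\,e^{cN\dist(x,\{a,b\})^2}\le N^Ce^{N\max F}.
\end{equation}
Fix permutations for which this holds.

Let $\mu_\zeta$ be the Gibbs measure tilted by $e^{\zeta M}$. This amounts to adding $\zeta/N$ to $h_{w_0}$. We only use $|\zeta|=O(\log N)$. For large $N$, the copies of vertices of $P$ then have fields at most $\gamma^{-4}\cdot\gamma^2\cdot\gamma=1/\gamma$.

By Lemma~\ref{lem:bethe}, the normalizer of $\mu_\zeta$ is at least $e^{N\max F+\max\{\zeta a,\zeta b\}}$. Comparing with \eqref{eqn:markov} has two consequences. First, $M$ is within $N^{-1/3}$ of $a$ or $b$, except with probability $e^{-\Omega(N^{1/3})}$. Second, for a large constant $C'$, the event $\mathcal E=\{M>(a+b)/2\}$ has probability $1-o(1)$ at $\zeta=C'\log N$ and $o(1)$ at $\zeta=-C'\log N$. By continuity, some $\zeta_0$ in between has $\mu_{\zeta_0}(\mathcal E)=1/2$.

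Put $\mu^\pm=\mu_{\zeta_0\pm C''\log N}$, for a large constant $C''$. On each of the two windows around $a$ and $b$, the extra tilt is constant up to a factor $1+O(N^{-1/3}\log N)$. It leaves one of the windows with probability $O(1/N)$. Hence
\[
 d_{\mathrm{TV}}\big(\mu_{\zeta_0},\tfrac12(\mu^-+\mu^+)\big)=O(N^{-1/4}),\qquad
 \Var_{\mu^\pm}M=O(N^{-2/3}),
\]
and the means of $M$ under $\mu^-$ and $\mu^+$ tend to $a$ and $b$.

Let $q_i^\pm$ be the marginal of the $i$th copy of $w_0$ under $\mu^\pm$. These numbers are bounded away from $0$ and $1$, because the degrees and the logarithms of the fields are bounded. A constant fraction of the indices satisfy $q_i^+-q_i^-\ge(b-a)/2$. Among these, $\Omega(N^{4/5})$ indices have their pairs $(q_i^-,q_i^+)$ in a common square of side $N^{-1/10}$.

Both $\mu^-$ and $\mu^+$ are ferromagnetic Gibbs measures. So the covariances between copies of $w_0$ are non-negative, and they sum to $O(N^{4/3})$. By averaging, some $k$ of the selected copies have all pairwise covariances $O(N^{4/3-8/5})=O(N^{-4/15})$ under both measures. Take these as the terminals. By repeated use of \eqref{eqn:newman}, their law under $\mu^\pm$ is within $O(N^{-1/10})$ of $\Ber(q^\pm)^{\otimes k}$, where $(q^-,q^+)$ is the pair of the first terminal. Every outcome has probability bounded below, so the error is also multiplicative. Taking $N=\mathrm{poly}(1/\eps)$ proves existence, with $c_0$ independent of $k$.

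It remains to find the gadget. Apart from the fixed fields of $G$, it uses at most $2|P|$ field values, all bounded below by a constant. Rounding them down to multiples of $N^{-2}$ changes every probability by a factor $1+O(1/N)$. So we sample the permutations several times, and enumerate these field values, the terminals, and $q^\pm$ on the same grid, subject to the stated bounds. There are polynomially many candidates.

Each candidate can be tested with the oracle. The partition function is multi-affine in the fields of the terminals. Therefore $2^k$ calls, in which each terminal field is either kept or halved, determine the law of the terminals to any inverse polynomial accuracy. We choose $N$ so that a candidate with error $\eps/4$ exists, and accept any candidate whose estimated error is at most $\eps/2$.
\end{proof}

\subsection{The Reduction}

\begin{proposition}\label{prop:hard}
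If $\lambda\ge1$ and $K(\lambda)>1/J_*$, then $K(\lambda)=\infty$ and $\Spin$ is \BIS-hard.
\end{proposition}

\begin{proof}
Attach a light leaf to each terminal of $\Gamma$, and divide the fields of the terminals by $r$. By \eqref{eqn:leaves}, the sum of the indicators of the leaves has variance $\Omega(k^2)$. Since $k$ is arbitrary, $K(\lambda)=\infty$.

For hardness we use a theorem of Cai et al.\ \cite[Theorem 2]{CGG16}. An anti-ferromagnetic Ising model with a non-trivial field, in the non-uniqueness region of the $\Delta$-regular tree, is \BIS-hard on bipartite graphs of maximum degree $\Delta$. Flip the spins on one side of such a graph. We obtain the following: for every rational $B>1$ there is $\Delta$ such that, for all rational $y\ne1$ close enough to $1$, the Ising model with edge matrix $\mat{B}{1}{1}{B}$ and fields in $\{y,1/y\}$ is \BIS-hard on graphs of maximum degree $\Delta$. Choose $B$ and $y$ with
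\[
 B^2\le1+c_0^2e^{-4J_*}(e^{J_*}-1),\qquad|y^{\pm1}-1|\le c_0(1-1/\gamma).
\]

Given such an instance on $n$ vertices, replace each vertex by a copy of $\Gamma$ with $k=\Delta+1$. Up to a factor $1\pm\eps$ per copy, each copy has a uniformly random phase in $\{-,+\}$, and its terminals are independent given the phase.

For each edge, join two unused terminals by a link of strength $J$, and multiply both of their fields by $e^{-\zeta}$, where $(J,\zeta)\in[0,J_*]^2$. The resulting interaction between phases $i$ and $j$ is
\[
 W_{ij}=\E\,e^{JXX'-\zeta(X+X')},\qquad X\sim\Ber(q^i),\ X'\sim\Ber(q^j)\text{ independent}.
\]
By monotonicity, $W_{++}\ge W_{--}$ at $\zeta=0$, and $W_{++}\le W_{--}$ at $\zeta=J_*$. Taking determinants gives
\[
 \frac{W_{++}W_{--}}{W_{+-}^2}=1+\frac{(q^+-q^-)^2e^{-2\zeta}(e^J-1)}{W_{+-}^2}.
\]
This equals $1$ at $J=0$, and is at least $B^2$ at $J=J_*$. By the Poincar\'e--Miranda theorem, some $(J,\zeta)$ gives $W_{++}=W_{--}=BW_{+-}$.

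In each copy, multiply the field of one more unused terminal by $z\in[1/\gamma,\gamma]$. This multiplies the odds of the phases by $\frac{1-q^++q^+z}{1-q^-+q^-z}$. By the choice of $y$, this ratio can be made equal to either $y$ or $1/y$.

All modified fields are at most $1\le\lambda$. A grid search finds the parameters to inverse polynomial accuracy. The new partition function is then $Z(\Gamma)^n$ times the Ising partition function times an explicit constant, up to a factor $e^{O(n\eps)}$. The oracle approximates both it and $Z(\Gamma)$, and $\eps$ may be any inverse polynomial.
\end{proof}

\subsection{Locating the Threshold}

We need one more lemma, proved in Section~\ref{sec:missing}.

\begin{lemma}\label{lem:CW}
If $1<\beta<\gamma$, then $K\big(\frac{\gamma-1}{\beta-1}\big)=\infty$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
The function $K$ is non-decreasing. By Proposition~\ref{prop:hard}, for $\lambda\ge1$ it is either at most $1/J_*$ or infinite.

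In a $\lambda_c$-instance, light vertices satisfy $\log(\lambda_c/\lambda_w)\ge4\log\gamma$. So Theorem~\ref{thm:susc} bounds the row sums of their covariance matrix. This matrix is entrywise non-negative, and hence $K(\lambda_c)<\infty$.

Next take a star with $k$ light leaves, and choose the field of the centre so that its marginal is $1/2$. By \eqref{eqn:leaves}, $K(\lambda)\ge\rho^2k/4$ once $\lambda$ is large enough. Taking $k$ large shows that $\ld<\infty$.

Every $\ld$-instance is a limit of instances whose fields are scaled down, and scaling down keeps light vertices light. Since $\ld\ge\lambda_c>1$, this gives $K(\ld)\le1/J_*$. Together with Lemma~\ref{lem:CW}, it follows that $\ld(\beta-1)<\gamma-1$.

Item (1) is now Proposition~\ref{prop:fpras} at $\lambda=\ld$. Item (2) is Proposition~\ref{prop:hard}, combined with the reduction to \BIS\ in \cite{GJ07}.
\end{proof}

\section{Missing Proofs}\label{sec:missing}

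\subsection{Monotonicity of the Random Cluster Formulation}

\begin{proof}[Proof of Lemma~\ref{lem:RC}]
If $\beta<1$, the Gibbs measure is that of the system $(1,\beta\gamma)$ with the smaller fields $\lambda_v\beta^{\deg(v)}$. So assume $\beta\ge1$. Then $\theta\le1/\Lambda\le1$.

For a component $C$ of the open edges, with $e(C)$ open edges, put $x_C=\theta^{e(C)}\prod_{u\in C}\lambda_u$. The weight of $\omega$ is $(\gamma-1)^{|\omega|}\prod_C(1+x_C)$. Given $\omega$, the components take spins independently, and $C$ has odds $x_C$ of spin $0$. Opening an edge can only decrease the value $x_C$ of the component of a given vertex. This proves (1) and the second half of (2).

For $0\le\vartheta\le1/\Lambda$, put $D=(1-X_u)(1-X_v)+\vartheta X_uX_v$ and $g(\omega)=\E[D\mid\omega]$. If $u$ and $v$ lie in different components, with values $x$ and $x'$, then
\[
 g=\frac{1+\vartheta xx'}{(1+x)(1+x')}.
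\]
If they lie in one component of value $x$, then $g=\frac{1+\vartheta x}{1+x}$. Both expressions are non-increasing in $x$ and $x'$ on $[0,\Lambda]$, and the first is at most the second. Hence $g$ is increasing in $\omega$.

For $\vartheta=\theta$, opening an edge $uv$ multiplies the weight of $\omega$ by $(\gamma-1)g(\omega)$. This gives log-supermodularity.

Now let $\vartheta=1/\Lambda$. By FKG, $\Cov(\E[X_w\mid\omega],g)\le0$. It remains to check that $\Cov(X_w,D\mid\omega)\le0$. This is clear if the component of $w$ contains both of $u,v$ or neither. If it contains only $u$, say, it follows from $\frac{x'}{\Lambda(1+x')}\le\frac1{1+x'}$.
\end{proof}

\subsection{Details about the Potential Function}

\begin{proof}[Proof of Lemma~\ref{lem:psi}]
(1) On $[1/\Lambda,\Lambda]$ the function is constant. For $x\le1/\Lambda$,
\[
 -x\psi_2'(x)=\frac{\kappa}{1+\Lambda}\Big(\frac\Lambda x+x\Big)\ge\kappa(2\cosh L-1)\ge L\coth L\ge1.
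\]

(2) We first check that $\psi=\max\{\psi_1,\psi_2\}$. On $(0,1/\Lambda]$ this follows from (1). On $[1/\Lambda,\Lambda]$, write $x=\Lambda e^{-2y}$ with $0\le y\le L$. We have $\frac{\Lambda-x}{\sqrt{\Lambda x}}=2\sinh y$ and $\frac{1+x}{\sqrt x}\le\frac{1+\Lambda}{\sqrt\Lambda}$. Therefore
\[
 \psi_2(x)\le2\kappa\sinh y\le2y=\psi_1(x).
\]
It is thus enough to prove (2) for $\psi_1$ and $\psi_2$ separately. For $\psi_1$ it is Lemma~\ref{lem:GL}. For $\psi_2$, after clearing denominators it follows from the identity
\begin{multline*}
 \big(\gamma-1-(\beta-1)x\big)\big((1+\Lambda\beta)x+\gamma+\Lambda\big)-(\beta\gamma-1)(\Lambda-x)(1+x)\\
 =\big(\gamma-1-\Lambda(\beta-1)\big)(\beta x^2+2x+\gamma),
\end{multline*}
whose right side is non-negative by Lemma~\ref{lem:GL}.

(3) Suppose $p_1<\frac1{1+\Lambda}$. By \eqref{eqn:affine}, the left side has slope $-\kappa$ in $p_1$. The right side has slope $-\kappa(\Lambda(1-p_2)+p_2/\Lambda)\le-\kappa$. So raising $p_1$ to $\frac1{1+\Lambda}$ only makes the claim stronger, and it preserves $p_1+p_2\le1$. The same holds for $p_2$. We may therefore assume that both ratios lie in $[1/\Lambda,\Lambda]$.

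Put $m_i=1-2p_i$, so that $m_1+m_2\ge0$, and let $g(m)=(1-m^2)\artanh m$. Multiplied by $4$, the claim reads
\[
 L(2-m_1^2-m_2^2)+2\big(g(m_1)+g(m_2)\big)\le2L(1+m_1m_2)+2L\coth L\cdot(m_1+m_2).
\]
We have $-m_1^2-m_2^2\le2m_1m_2$ and $L\coth L\ge1$. Also $g$ is odd and $g'\le1$, so $g(m_1)+g(m_2)\le m_1+m_2$. The claim follows.
\end{proof}

\subsection{The Ising Case of Lemma~\ref{lem:edges}}

A related bound was proved by Chen and Zhang \cite{CZ23}; we give a direct argument. Here $\beta=\gamma$ and $\lambda<1$. In the spins $s_v=1-2X_v$, the model has couplings $J_e=\frac12\log\beta$ and positive fields. Put $m_v=\E s_v$, $\tau=\tanh J_e$, and $\mathcal D=\sum_e\partial/\partial J_e$. We use the Griffiths inequalities \cite{KS68}: expectations of products of spins are non-negative and non-decreasing in each $J_e$.

For $e=ab$, we have $\E[\omega_e\mid\sigma]=\frac{\beta-1}{2\beta}(1+s_as_b)$. So it suffices to bound $\mathcal Dm_v$. We show, by induction on the number of edges, that
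\[
 \mathcal Dm_v\le Cm_v-\frac2\tau,\qquad\text{where }C=\frac{2(1+\lambda)}{\tau(1-\lambda)}.
\]
If $v$ is isolated, this holds because $m_v\ge\frac{1-\lambda}{1+\lambda}$. Otherwise delete an edge $uv$, and let $m'_u$, $m'_v$, and $c=\E s_us_v$ refer to the smaller graph. Then $(1+\tau c)m_v=m'_v+\tau m'_u$. Since $\mathcal Dc\ge0$,
\[
 (1+\tau c)\,\mathcal Dm_v\le\mathcal Dm_v'+\tau\mathcal Dm'_u+(1-\tau^2)(m'_u-cm_v).
\]
Moreover,
\[
 m'_u-cm_v\le(m'_u-m'_v)+(1-c)m'_v\le2(1-c).
\]
By induction, $(1+\tau c)\mathcal Dm_v$ is at most
\[
 C(1+\tau c)m_v-\frac2\tau(1+\tau)+2(1-c)=(1+\tau c)\Big(Cm_v-\frac2\tau\Big).\qed
\]

\subsection{Proofs of Lemma~\ref{lem:two} and Lemma~\ref{lem:CW}}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
For $x<y<z$, let $D_t(x,y,z)$ be the height at $y$ of the chord of $F_t$ over $[x,z]$, minus $F_t(y)$. For $t<t'$, the hypothesis gives
\begin{equation}\label{eqn:chord}
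 D_{t'}(x,y,z)\ge D_t(x,y,z)+\frac{t'-t}{2}(y-x)(z-y).
\end{equation}
Call $y$ a \emph{contact point} if $F_t$ meets its concave envelope there. Equivalently, $D_t(x,y,z)\le0$ for all $x<y<z$. The set of contact points is closed and contains $0$ and $1$. By \eqref{eqn:chord}, it shrinks as $t$ grows.

Fix $x_0$ strictly between two maximizers of $F_0$. By \eqref{eqn:chord}, it is not a contact point for any $t>0$. Let $a_t<x_0<b_t$ be the nearest contact points. These are monotone in $t$, so both are differentiable at almost every $t$. Fix such a $t\in(0,t_0)$, and write $a=a_t$ and $b=b_t$.

Let $\ell$ be the affine function that agrees with the envelope on $[a,b]$, and let $-h$ be its slope. The envelopes converge uniformly as $t\to0$, and the envelope of $F_0$ is constant near $x_0$. So $h\to0$ as $t\to0$. The function $g=\ell-F_t$ is non-negative and vanishes at $a$ and $b$. We must bound it from below.

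By differentiability, there is $C>1/\min\{t,t_0-t\}$ such that
\[
 |a_{t\pm\delta}-a|\le C\delta\quad\text{and}\quad|b_{t\pm\delta}-b|\le C\delta\qquad\text{for }0<\delta\le1/C.
\]
Let $d=\dist(x,\{a,b\})>0$ and $\delta=d/(2C)$.

If $a<x<b$, put $a'=a_{t-\delta}\le x-d/2$ and $b'=b_{t-\delta}\ge x+d/2$. Then $D_{t-\delta}(a',x,b')\ge0$. By \eqref{eqn:chord},
\[
 g(x)\ge D_t(a',x,b')\ge\frac\delta2(x-a')(b'-x)=\Omega(d^2),
\]
where we used that $b'-a'\ge b_{t-1/C}-a_{t-1/C}>0$.

If $x<a$, put $a'=a_{t+\delta}\in[x+d/2,a]$. Then $D_t(x,a',b)\ge-g(x)$, whereas $D_{t+\delta}(x,a',b)\le0$. By \eqref{eqn:chord}, $g(x)\ge\delta d(b-a)/4=\Omega(d^2)$. The case $x>b$ is symmetric.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:CW}]
Let $\lambda=\frac{\gamma-1}{\beta-1}>1$. Consider a path of $j$ edges whose inner vertices have field $\lambda$. By matrix multiplication it acts, up to a constant, as a single edge with parameters $(1+t_j/\lambda,\,1+t_j)$, where
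\[
 t_1=\gamma-1,\qquad t_{j+1}=\frac{(\gamma-1)t_j}{\lambda+\gamma+t_j}.
\]
In particular $t_j\to0$. Since $\log\lambda>2\frac{\lambda-1}{\lambda+1}$, we can fix $z$ with
\[
 \frac{4\lambda}{\lambda+1}<z<\frac{2\lambda\log\lambda}{\lambda-1}.
\]
Take $n=\lfloor z/t_j\rfloor$ vertices, join every pair by such a path, and give each of them the field
\[
 y=\Big(\frac{1+t_j}{1+t_j/\lambda}\Big)^{(n-1)/2}.
\]
As $j\to\infty$, we have $\log y\to\frac z2(1-1/\lambda)<\log\lambda$.

The $n$ spins follow the zero-field Curie--Weiss model, at an inverse temperature tending to $\frac z4(1+1/\lambda)>1$. So the average $M$ of their indicators converges in law to the uniform distribution on two points $0<a<b<1$. By exchangeability, any $k$ of the spins are asymptotically independent given the phase.

Fix $k$, and attach a light leaf to each of $k$ of these vertices. In the limit, this multiplies the weights of the phases by $(1-a+ar)^k$ and $(1-b+br)^k$. A tilt $e^{\zeta M}$ with a fixed $\zeta$ restores the balance. It changes $y$ by a factor $1+O(1/n)$, so all fields remain at most $\lambda$ for large $j$.

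In the two phases, the $k$ vertices now have limiting means $\frac{ar}{1-a+ar}$ and $\frac{br}{1-b+br}$. These differ by a constant independent of $k$. By \eqref{eqn:leaves}, the sum of the indicators of the leaves has variance $\Omega(k^2)$. Hence $K(\lambda)=\Omega(k)$ for every $k$.
\end{proof}

\end{document}
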